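\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{A Master Inequality for Oblivious Adversaries and Optimal Switching Regret with an Unknown Number of Switches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the adversarial bandit problem with $K$ arms and $T$ rounds, the switching regret compares the learner with a sequence of arms made of $S$ constant pieces. A longstanding question asks whether the order $\sqrt{SKT}$ can be attained without knowing $S$. The answer is known to be negative for adaptive adversaries. We show that it is positive for oblivious ones: a single algorithm, whose only input is $K$, has expected regret at most $C\sqrt{SKT}$ for all $S$ and $T$, where $C$ is a universal constant. This matches the lower bound, and it removes the logarithmic factor from the classical upper bounds even when $S$ is known. In analogy with the approach of Wu \& Zhang \cite{WZ} to master equations, we regard an oblivious adversary as a deterministic control acting on the law of the learner's state, and we examine a test function only on a set of laws which no such control can leave. The resulting estimate is used twice, first to detect an arm that has become good, and then to show that the profits from these detections pay for further exploration.
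\end{abstract}

\noindent{\bf Keywords.} Adversarial bandits, switching regret, oblivious adversary, parameter-free learning, master equation, deterministic controls

\medskip
\noindent{\it 2020 AMS Mathematics subject classification:} 68Q32, 62L05, 93E20, 60J10

\section{Introduction}

The adversarial multi-armed bandit problem of Auer, Cesa-Bianchi, Freund, \& Schapire \cite{ACFS} is a basic model for sequential decisions under partial information. In each of $T$ rounds a learner chooses one of $K$ arms and sees the reward of that arm only. General accounts are given by Bubeck \& Cesa-Bianchi \cite{BC} and Lattimore \& Szepesv\'ari \cite{LS}. When the best arm changes over time, one follows Herbster \& Warmuth \cite{HW} and compares the learner with a sequence of arms made of $S$ constant pieces. The algorithm Exp3.S of \cite{ACFS} has regret $O(\sqrt{SKT\log(KT)})$ against this benchmark if it is told $S$, and $O(S\sqrt{KT\log(KT)})$ if it is not. However, $S$ belongs to the benchmark rather than to the rewards, and the relevant value is known only in hindsight. Whether one algorithm can attain the order $\sqrt{SKT}$ for all $S$ at once, even up to logarithms, is a longstanding question, see e.g. Foster, Krishnamurthy, \& Luo \cite{FKL}, Marinov \& Zimmert \cite{MZ}, and Qian \& Wei \cite{QW}.

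We answer this question for oblivious adversaries, namely when the rewards are arbitrary but are fixed before the game starts. Theorem \ref{thm-main} provides an algorithm, depending on $K$ alone, whose expected regret is at most $C\sqrt{SKT}$ for every horizon and every comparison sequence. There is no logarithmic factor, and thus adapting to $S$ costs only a constant.

Several related cases are well understood. Under full information one can adapt to $S$ by having small regret on every time interval, but Daniely, Gonen, \& Shalev-Shwartz \cite{DGS} showed that this route is closed under bandit feedback. For stochastic rewards whose distribution changes $S$ times, the order $\sqrt{SKT}$ was obtained up to logarithms, without knowing $S$, by Auer, Gajane, \& Ortner \cite{AGO}, Chen, Lee, Luo, \& Wei \cite{CLLW}, and Wei \& Luo \cite{WL}. Abbasi-Yadkori, Gy\"orgy, \& Lazi\'c \cite{AGL} and Suk \& Kpotufe \cite{SK} count only the changes of the best arm, or only the significant ones. In these works $S$ is a single number determined by the environment, and the algorithm restarts when it detects a change. For arbitrary rewards that number may be very large, while the regret against a constant arm still has to be $O(\sqrt{KT})$. In this generality the bandit-over-bandit technique of Cheung, Simchi-Levi, \& Zhu \cite{CSZ} leaves an additional term of order $T^{3/4}$. Marinov \& Zimmert \cite{MZ} proved that optimal adaptation is impossible if the adversary may react to the learner. The closest positive result we know is \cite{QW}, which attains the optimal static and dynamic regrets simultaneously, up to logarithms, for noiseless losses and an oblivious adversary. It concerns those two benchmarks rather than all values of $S$. Even for known $S$, the best earlier bound we are aware of, by Audibert \& Bubeck \cite{AB}, contains the factor $\sqrt{\log(KT/S)}$. The subject is active, and this account may miss very recent preprints.

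In light of \cite{MZ}, a proof has to distinguish the two kinds of adversary. The usual potential arguments cannot do so, because they establish an inequality at every state of the learner and for every reward vector. We state our key estimate instead in the language of Wu \& Zhang \cite{WZ} on master equations. An oblivious adversary is a controller restricted to deterministic controls. For such a controller the proper state variable is the law of the underlying process, and the supremum over controls stands outside the expectation, see \cite[Section 3.1]{WZ} and Saporito \& Zhang \cite{SZ}. The main device of \cite{WZ} is to examine test functions only on a special set of laws, which is small and yet contains everything the admissible dynamics can reach. We make a similar restriction for the random walk by which the learner explores an arm. We find a set of laws that is invariant under all deterministic controls, and a test function that satisfies the master inequality on this set, though not outside it. In \cite{WZ} the restriction is made to gain compactness. Our test function is explicit, so we need only the invariance.

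Our second task is to pay for exploration. The regret against a constant arm allows a total exploration cost of order $\sqrt{KT}$. With this budget, a period in which some arm gains $g$ over the learner is noticed with probability of order $g/\sqrt{KT}$, and then yields a profit of order $g$. If there are $S$ such periods, the total profit exceeds the budget precisely when $Sg$ exceeds $\sqrt{SKT}$. So exploration becomes profitable at the point where more of it is needed. The idea of financing exploration by negative regret appears in \cite{QW}, and randomly started tests at many scales are used in \cite{AGO,CLLW,WL}. To avoid a logarithmic loss we let the scales share the rounds by priority, and we let the length of the learning epochs move both up and down.

Section \ref{sect-main} states the main theorem and two consequences. The master inequality is proved in Section \ref{sect-master}. In Section \ref{sect-explore} we use it to turn the regret of a given policy into profit, one scale at a time. Section \ref{sect-proof} combines the scales and completes the proof.

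\section{The switching regret}
\label{sect-main}

\subsection{The setting and the main result}

Fix $K\ge2$ and denote $[K]:=\{1,\dots,K\}$ and $\N:=\{0,1,\dots\}$. Time intervals always consist of integers. An oblivious adversary chooses a deterministic sequence $r_t\in[0,1]^K$, $t\ge1$. In round $t$ the learner selects $A_t\in[K]$, using its past observations and private randomization, and observes $r_t(A_t)$. For $u=(u_1,\dots,u_T)\in[K]^T$, define
\begin{equation}
S(u):=1+\#\{t<T:u_t\ne u_{t+1}\},\qquad
R_T(u):=\E\Big[\sum_{t=1}^T\big(r_t(u_t)-r_t(A_t)\big)\Big].
\end{equation}
The sequence $u$ may depend on all the rewards. The letter $C$ denotes universal constants, whose values may differ between occurrences.

\begin{thm}
\label{thm-main}
There is an algorithm with input $K$ only such that, for all reward sequences, all $T\ge1$, and all $u\in[K]^T$,
\begin{equation}
\label{main}
R_T(u)\le C\sqrt{S(u)KT}.
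\end{equation}
\end{thm}

The proof is given in Section \ref{sect-proof}.

\begin{rem}
(i) The order is optimal. By \cite[Theorem 5.1]{ACFS}, for each $n$ there is a distribution on reward sequences under which every algorithm has expected regret at least $\frac1{20}\min(\sqrt{Kn},n)$ in $n$ rounds against the best constant arm. When $SK\le T$, concatenating $S$ independent copies with $n=\lfloor T/S\rfloor$ gives a lower bound of order $\sqrt{SKT}$, also for algorithms that know $S$ and $T$.

(ii) The bound concerns the expected regret. We do not claim a high probability version, and we make no attempt to optimize $C$.
\end{rem}

\subsection{Some consequences}

\begin{cor}
The algorithm of Theorem \ref{thm-main} has the following properties.

(i) For any probability vectors $w_1,\dots,w_T$ on $[K]$, with $P:=\frac12\sum_{t<T}\|w_{t+1}-w_t\|_1$,
\[
\E\Big[\sum_{t=1}^T\big(w_t\cdot r_t-r_t(A_t)\big)\Big]\le C\sqrt{(1+P)KT}.
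\]

(ii) Let the reward sequence be random and independent of the learner's randomization. Denote $\bar r_t:=\E[r_t]$ and $V:=\sum_{t<T}\|\bar r_{t+1}-\bar r_t\|_\infty$. If $u^*_t$ maximizes $\bar r_t$ for each $t$, then
\[
\E\Big[\sum_{t=1}^T\big(\bar r_t(u_t^*)-r_t(A_t)\big)\Big]
\le C\min\Big(\sqrt{S(u^*)KT},\ \sqrt{KT}+(KV)^{1/3}T^{2/3}\Big).
\]
\end{cor}

\begin{proof}
(i) Let $u$ be a Markov chain with marginals $w_t$ whose consecutive values are maximally coupled. Then $\E[S(u)]=1+P$. Average \eqref{main} over $u$ and apply Jensen's inequality.

(ii) Conditioning on the rewards gives the first bound, and also the second when $V=0$. If $V>0$, cut time into intervals of length at most $\ell:=\lceil(KT^2/V^2)^{1/3}\rceil$, using $\lceil T/\ell\rceil$ intervals. On each of them let $u$ equal the initial value of $u^*$. The left side is then at most $C\sqrt{(1+T/\ell)KT}+2\ell V$. Since $V\le T$, we have $\ell\le2(KT^2/V^2)^{1/3}$, and the claim follows.
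\end{proof}

\section{A master inequality for deterministic controls}
\label{sect-master}

Fix $\pi\in(0,\frac12]$ and the control set
\[
A:=\{\alpha=(\alpha^+,\alpha^-)\in[0,1]^2:\alpha^++\alpha^-\le1\}.
\]
Let $Q^\alpha$ be the following transition kernel on $\N$. From $x\ge1$ the walk moves to $x\pm1$ with probability $\alpha^\pm$. From $0$ it moves to $1$ with probability $\pi\alpha^+$. Otherwise it stays where it is. Under deterministic controls $\alpha_t$, its law satisfies $\mu_t=\mu_{t-1}Q^{\alpha_t}$.

We want to show that the walk gets far from $0$ when the total drift $\sum_t(\alpha^+_t-\alpha^-_t)$ is large, however that drift is arranged in time. Write $F_\mu(x):=\mu(\{0,\dots,x\})$, and introduce
\begin{equation}
\label{Ppi}
\cP_\pi:=\big\{\mu:F_\mu(x-1)\ge(1-\pi)F_\mu(x)\text{ for all }x\ge1\big\},
\qquad \varphi(\mu):=\log F_\mu(0).
\end{equation}
The set $\cP_\pi$ is loosely analogous to the set $\cP_L$ in \cite{WZ}. For $\mu\in\cP_\pi$ we have
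\begin{equation}
\label{tail}
F_\mu(x)\le(1-\pi)^{-x}F_\mu(0)\le e^{2\pi x}F_\mu(0).
\end{equation}
In particular, $\varphi$ is finite on $\cP_\pi$.

\begin{thm}
\label{thm-master}
(i) $\delta_0\in\cP_\pi$, and $\mu Q^\alpha\in\cP_\pi$ for all $\mu\in\cP_\pi$ and $\alpha\in A$.

(ii) For every $\mu\in\cP_\pi$,
\begin{equation}
\label{master}
\sup_{\alpha\in A}\Big[\varphi(\mu Q^\alpha)-\varphi(\mu)+\pi(\alpha^+-\alpha^-)-2\pi^2\alpha^-\Big]\le0.
\end{equation}
\end{thm}

\begin{proof}
Clearly $\delta_0\in\cP_\pi$. Let $\mu\in\cP_\pi$, denote $F:=F_\mu$ and $\tilde F:=F_{\mu Q^\alpha}$, and set $F(-1):=(1-\pi)F(0)$. With this convention,
\[
\tilde F(x)=\alpha^+F(x-1)+(1-\alpha^+-\alpha^-)F(x)+\alpha^-F(x+1),\qquad x\ge0.
\]
Since $F(y-1)\ge(1-\pi)F(y)$ for every $y\ge0$, a termwise comparison gives $\tilde F(x-1)\ge(1-\pi)\tilde F(x)$ for $x\ge1$. This proves (i). Moreover, $F(1)\le F(0)/(1-\pi)\le(1+\pi+2\pi^2)F(0)$, and hence
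\[
\tilde F(0)\le\big[1-\pi\alpha^++(\pi+2\pi^2)\alpha^-\big]F(0).
\]
Taking logarithms proves (ii).
\end{proof}

The next example shows that we need both the restriction to $\cP_\pi$ and the restriction to deterministic controls.

\begin{eg}
Let $\pi\le\frac14$.

(i) For $\mu=\frac12(\delta_0+\delta_1)$ and $\alpha=(0,1)$, the bracket in \eqref{master} equals $\log2-\pi-2\pi^2>0$.

(ii) Start at $0$ and use the closed-loop control which equals $(1,0)$ at $x=0$ and $(0,1)$ elsewhere. The expected total drift in $n$ steps is at least $(1-2\pi)n$, but the walk never exceeds $1$. This corresponds to an adaptive adversary who spoils an arm as soon as the learner starts to examine it.
\end{eg}

We shall apply Theorem \ref{thm-master} through the following comparison result.

\begin{cor}
\label{cor-escape}
Let $m\ge1$ be an integer, $\alpha_1,\dots,\alpha_n\in A$ be deterministic, and $Y$ be an $\N$-valued process adapted to a filtration $(\cG_t)$. Assume that, on $\{\max_{s<t}Y_s<m\}$, the conditional law of $Y_t$ given $\cG_{t-1}$ stochastically dominates $Q^{\alpha_t}(Y_{t-1},\cdot)$. Then
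\begin{equation}
\label{escape}
\PP\Big(\max_{t\le n}Y_t<m\,\Big|\,\cG_0\Big)
\le\exp\Big(2\pi m-\pi\sum_{t=1}^n(\alpha_t^+-\alpha_t^-)+2\pi^2\sum_{t=1}^n\alpha_t^-\Big).
\end{equation}
\end{cor}

\begin{proof}
Set $\psi_n:=\one_{\{0,\dots,m-1\}}$ and $\psi_{t-1}:=Q^{\alpha_t}\psi_t$. Each $Q^\alpha$ is stochastically monotone, because it is translation invariant away from $0$ and $\pi\alpha^+\le1-\alpha^-$. So each $\psi_t$ is nonincreasing, and $\psi_t(Y_t)\one_{\{Y_s<m\text{ for all }s<t\}}$ is a supermartingale. The left side of \eqref{escape} is therefore at most
\[
\psi_0(Y_0)\le\psi_0(0)=F_{\mu_n}(m-1),\qquad\text{where }\mu_n:=\delta_0Q^{\alpha_1}\cdots Q^{\alpha_n}.
\]
By Theorem \ref{thm-master} (i) the flow of laws stays in $\cP_\pi$. Sum \eqref{master} along this flow, and use $\varphi(\delta_0)=0$ and \eqref{tail}.
\end{proof}

\section{Self-financing exploration}
\label{sect-explore}

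\subsection{Duels and bursts}

In this section we fix a deterministic sequence of \emph{gaps} $\Delta_t\in[-1,1]^K$, $t\ge1$. Later $\Delta_t(a)$ will be the advantage of arm $a$ over a base learner. In round $t$ a procedure may \emph{duel} one arm $a$. It then observes $\xi_t\in\{-1,1\}$, whose conditional mean, given the past and this choice, is $\Delta_t(a)$. If there is no duel, we set $\xi_t:=0$. All processes are adapted to a filtration $(\cG_t)$, which may carry additional information. The random choices in round $t$ use fresh randomness, independent of $\cG_{t-1}$.

\begin{defn}
Let $g\ge1$. An interval $(s,e]$ is a \emph{$g$-burst} of arm $a$ if the sums $G_t:=\sum_{s<i\le t}\Delta_i(a)$ satisfy $G_t\ge0$ for all $t\in(s,e]$, and $G_e\ge800g$.
\end{defn}

\begin{lem}
\label{lem-burst}
For any finite interval $J$ and any arm $a$, there are disjoint $g$-bursts of $a$ in $J$, determined by $(J,a,\Delta,g)$, such that
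\[
\sum_{i\in J,\ i\le t}\Delta_i(a)\le801g\,(1+n_t),\qquad t\in J,
\]
where $n_t$ is the number of these bursts that end by time $t$.
\end{lem}

\begin{proof}
Let $G$ denote the partial sums on $J$, starting from the value $0$. Let $e$ be the first time at which $G$ exceeds its running minimum by at least $800g$, and let $s<e$ be a time at which that minimum is attained. Then $(s,e]$ is a $g$-burst, and $G\le801g$ up to time $e$. If there is no such $e$, then $G\le800g$ on $J$. Now repeat the construction on the part of $J$ after $e$.
\end{proof}

\subsection{The collector}

Let $g\ge1$ and $\theta,\pi\in(0,1]$ satisfy
\begin{equation}
\label{parameters}
m:=\theta g/K\in\{1,2,\dots\},\qquad \pi\le\tfrac12,\qquad \pi m\le1.
\end{equation}
The \emph{collector} $\cC(g,\theta,\pi)$ keeps two counters for each arm, $x_a\in\{0,\dots,m-1\}$ and $y_a\in\{1,2,\dots\}$. Initially $x_a=0$ and $y_a=1$. In each round in which it is operating, it is called with probability $\theta$. When called, it makes one of the following two moves, with equal probabilities.

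\begin{itemize}
\item \emph{Probe.} Choose $a\in[K]$ uniformly. If $x_a\ge1$, duel $a$. If $x_a=0$, duel $a$ with probability $\pi$; such a duel is called a \emph{launch}. After a duel, replace $x_a$ by $(x_a+\xi_t)^+$. If the result is $m$, make a \emph{transfer}: reset $x_a$ to $0$ and add $m$ to $y_a$.

\item \emph{Draw.} Let $w_a:=(y_a^2-1)/(Km^2)$ and $w:=\sum_aw_a$. If $w\le1$, choose $a$ with probability $w_a$, duel it, and add $\xi_t$ to $y_a$; with probability $1-w$ do nothing. If $w>1$, choose $a$ with probability $w_a/w$, subtract $1$ from $y_a$, and pay out one \emph{coin}, without a duel.
\end{itemize}

The probe is a randomly started cumulative sum test in the sense of Page \cite{Page}. The draw resembles the birth and death urn of Ivanova, Rosenberger, Durham, \& Flournoy \cite{IRDF}, with quadratic weights suggested by \cite{AB}.

The quantity $\sum_a(x_a+y_a-1)$ is nonnegative and starts at $0$. It falls by $1$ with each coin. In a duel it changes by $\xi_t$, except that a lost launch leaves it unchanged. Therefore, at all times,
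\begin{equation}
\label{account}
\text{sum of the duel outcomes}\ \ge\ \#\text{coins}-\#\text{launches}.
\end{equation}

\begin{lem}
\label{lem-collect}
Let $I=(s,e]$ be a $g$-burst with $|I|\le gm/8$, and assume $\cC(g,\theta,\pi)$ operates throughout $I$. Then, whatever its state at time $s$,
\[
\PP\big(\text{at least $8\theta g$ coins are paid in }I\,\big|\,\cG_s\big)\ge\tfrac78\big(1-e^{-4\pi m}\big).
\]
\end{lem}

\begin{proof}
Let $a$ and $G$ be the arm and the partial sums of the burst. Since $800g\le|I|\le gm/8$, we have $m\ge6400$.

{\it Step 1.} We first obtain a transfer. Let $t_1$ be the first time with $G_{t_1}\ge14g$. Then $G\le15g$ on $(s,t_1]$, and $t_1<e$. Until it reaches $m$, the counter $x_a$ has transition kernels $Q^{\alpha_t}$, where
\[
\alpha_t^\pm=\frac{\theta}{2K}\cdot\frac{1\pm\Delta_t(a)}2=\frac{m}{2g}\cdot\frac{1\pm\Delta_t(a)}2.
\]
On $(s,t_1]$ we have $\sum(\alpha_t^+-\alpha_t^-)\ge7m$ and $\sum\alpha_t^-\le m^2/16$. Let $\rho$ be the time of the first transfer for $a$ after $s$. By Corollary \ref{cor-escape} and $\pi m\le1$,
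\begin{equation}
\label{transfer}
\PP(\rho>t_1\,|\,\cG_s)\le\exp\big(2\pi m-7\pi m+\pi^2m^2/8\big)\le e^{-4\pi m}.
\end{equation}

{\it Step 2.} We now work on $\{\rho\le t_1\}$. Let $v_t$ be the value of $2gm/y_a$ after round $t$, and $\Lambda_t$ the number of coins paid in $(\rho,t]$. Then $v_\rho\le2g$. Define
\[
\zeta:=e\wedge\inf\{t\ge\rho:\ v_t\ge800g\ \text{ or }\ \Lambda_t\ge8\theta g\}.
\]
Consider a round $t\in(\rho,\zeta]$, and let $y$ be the value of $y_a$ before it. Then $y>m/400\ge2$. A probe can only decrease $v$. If $w\le1$, arm $a$ is dueled in a draw with probability $\theta w_a/2=(y^2-1)/(2gm)$. Hence
\[
\E[v_t-v_{t-1}\,|\,\cG_{t-1}]
\le(y^2-1)\Big[\frac{1+\Delta_t(a)}{2(y+1)}+\frac{1-\Delta_t(a)}{2(y-1)}-\frac1y\Big]
=\frac1y-\Delta_t(a).
\]
If $w>1$, a coin is paid with probability $\theta/2$, and
\[
\E[v_t-v_{t-1}\,|\,\cG_{t-1}]\le(y^2-1)\Big[\frac1{y-1}-\frac1y\Big]=1+\frac1y.
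\]
In both cases the conditional drift of $v+G-\frac4\theta\Lambda$ is at most $1/y\le400/m$. As $8\theta g$ is an integer, $\Lambda_\zeta\le8\theta g$. Consequently,
\[
\E[v_\zeta+G_\zeta\,|\,\cG_\rho]\le2g+15g+32g+\frac{400}m\cdot\frac{gm}8=99g.
\]
Both $v$ and $G$ are nonnegative, and $v_\zeta+G_\zeta\ge800g$ on $\{\Lambda_\zeta<8\theta g\}$. By Markov's inequality this event has conditional probability less than $\frac18$. Together with \eqref{transfer}, this proves the lemma.
\end{proof}

\subsection{The monitor}

With $\theta=\frac12$ and $\pi=1/m$, a collector catches each sufficiently short burst with a fixed probability, but its launches cost about $K/g$ per round. We therefore run it only while it can be paid for. Fix $k\in\N$, and denote
\begin{equation}
\label{scales}
\tau:=4^kK,\qquad h:=2^kK=\sqrt{K\tau},\qquad g_j:=4^{-j}h,\qquad\theta_j:=2^{-j-1},
\end{equation}
where $j$ ranges over $\cJ:=\{j\ge1:g_j\ge4K\}$. In this subsection we fix $j\in\cJ$ and write
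\[
g:=g_j,\qquad\theta:=\theta_j,\qquad N:=16^j=\frac{K\tau}{g^2},\qquad d:=\frac{g^2}{16K}=\frac{\tau}{16N}.
\]
Note that $d$ is a positive integer. \emph{Monitor $j$} owns two collectors with separate counters,
\[
\text{the \emph{main collector} }\ \cC\Big(g,\frac12,\frac{2K}g\Big)
\qquad\text{and the \emph{scout} }\ \cC\Big(g,\theta,\frac{K}{\theta^2Ng}\Big).
\]
The number $\theta g/K$ is a power of $2$. If it is less than $1$, the scout is replaced by a procedure that does nothing when called. Otherwise the scout satisfies \eqref{parameters} with $\pi m=1/(\theta N)\le\frac14$. The main collector always satisfies \eqref{parameters}, with $\pi m=1$. The length restriction in Lemma \ref{lem-collect} reads $|I|\le d$ for the main collector and $|I|\le2\theta d$ for the scout.

The monitor also has a timer $b\in\N$, initially $0$. It is \emph{awake} in a round if $b\ge1$ at the start of that round. Each round consists of three operations.

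\begin{enumerate}
\item Draw $U$ uniformly from $[0,1]$. If $U\le\theta$, call the scout. If $U>\frac12$ and the monitor is awake, call the main collector.
\item If a coin is paid, issue a \emph{ticket} with probability $1/g$. Independently, issue a \emph{free ticket} with probability $1/(\theta\tau)$.
\item Replace $b$ by $(b-1)^+$, and then add $2d$ for each ticket just issued, of either kind.
\end{enumerate}

Thus the scout always operates, and the main collector operates in the awake rounds. Let $Z_t$ denote the total number of tickets issued by time $t$.

\begin{prop}
\label{prop-monitor}
Let $\sigma\le\tau$ be a stopping time, and $u$ a deterministic sequence of arms with at most $S$ constant pieces.

(i) $\displaystyle\E\Big[\sum_{t\le\sigma}\xi_t\Big]\ge\frac g2\,\E[Z_\sigma]-\frac{2g}\theta$.

(ii) $\displaystyle\E\Big[\sum_{t\le\sigma}\one_{\{\text{awake in round }t\}}\Delta_t(u_t)\Big]\le Cg\big(\E[Z_\sigma]+S\big)$.

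(iii) If $Z_\sigma\le z$ a.s. for a constant $z$, then $\displaystyle\E\Big[\sum_{t\le\sigma}\Delta_t(u_t)\Big]\le Cg\,(z+S+N)$.
\end{prop}

\begin{proof}
{\it Step 1.} We prove (i). The expected number of free tickets by time $\sigma$ is at most $1/\theta$. By optional stopping, the expected number of coins is then at least $g\E[Z_\sigma]-g/\theta$. There are at most $2dZ_\sigma$ awake rounds by time $\sigma$, and in each of them the main collector launches with probability at most $K/(2g)$. So its expected number of launches is at most $g\E[Z_\sigma]/16$. For the scout this number is at most
\[
\tau\cdot\frac\theta2\cdot\frac K{\theta^2Ng}=\frac g{2\theta}.
\]
Now (i) follows from \eqref{account}.

{\it Step 2.} Let $I=(s,e]$ be a $g$-burst with $|I|\le d$, and let $E_I$ be the event that a ticket is issued in $I$. We claim that
\begin{equation}
\label{ticket}
\PP(E_I\,|\,\cG_s)\ge\tfrac34\ \text{ on }\{b_s\ge|I|\},
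\qquad\text{and}\qquad
\PP(E_I\,|\,\cG_s)\ge\kappa:=\frac1{16N}\ \text{ a.s.}
\end{equation}
On $\{b_s\ge|I|\}$ the main collector operates throughout $I$, so its evolution there is independent of the ticket lotteries. By Lemma \ref{lem-collect} it pays at least $4g$ coins with probability at least $\frac78(1-e^{-4})$. These coins produce a ticket with probability at least $1-e^{-4}$. The first claim follows, since $\frac78(1-e^{-4})^2>\frac34$.

For the second claim, assume first that $|I|>2\theta d$. Then a free ticket is issued in $I$ with probability at least $1-e^{-2d/\tau}=1-e^{-1/(8N)}\ge\kappa$. Assume next that $|I|\le2\theta d$. Since $|I|\ge800g$, this forces $\theta g/K\ge1$, so the scout is a genuine collector. Its evolution never depends on the lotteries. By Lemma \ref{lem-collect} and the inequality $1-e^{-x}\ge x/3$ on $[0,2]$,
\[
\PP(E_I\,|\,\cG_s)\ge\frac78\big(1-e^{-4/(\theta N)}\big)\big(1-e^{-8\theta}\big)\ge\frac78\cdot\frac4{3\theta N}\cdot\frac{8\theta}3\ge\kappa.
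\]

{\it Step 3.} We prove (ii). Begin a window of $d$ rounds whenever $b$ is a positive multiple of $d$ at the start of a round. These windows partition the awake rounds, and at most $2Z_\sigma$ of them begin by time $\sigma$. Cut them at the switches of $u$. At most $2Z_\sigma+S$ of the resulting pieces begin by time $\sigma$.

Apply Lemma \ref{lem-burst} to each piece, and let $\nu$ be the number of bursts that begin by time $\sigma$. The gaps are deterministic, so the bursts in a window are known before its first round. The first bound in \eqref{ticket} thus applies to each of them. At most one burst begins by time $\sigma$ and ends after it. Therefore $\frac34\E[\nu]\le\E[Z_\sigma]+1$. By Lemma \ref{lem-burst}, the sum in (ii) is at most $801g(2Z_\sigma+S+\nu)$, and (ii) follows.

{\it Step 4.} We prove (iii) by applying the master inequality to the timer. Cut $[1,\tau]$ into at most $P:=16N+S$ deterministic pieces of length at most $d$, on each of which $u$ is constant. Apply Lemma \ref{lem-burst} to each piece, and cut again at the right end of every burst. This gives a deterministic partition into \emph{cells} of length at most $d$. Each cell contains at most one of the selected bursts, and at most $P$ cells contain none.

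Let $Y_i$ be the value of $\lfloor b/d\rfloor$ at the end of cell $i$, with $Y_0=0$. We always have $Y_i\ge(Y_{i-1}-1)^+$. If a ticket is issued in cell $i$, then $Y_i\ge Y_{i-1}+1$. Moreover, if $Y_{i-1}\ge1$, then the timer already covers all of cell $i$. By \eqref{ticket}, $Y$ satisfies the assumption of Corollary \ref{cor-escape} with $\pi=\kappa$ and
\[
\alpha_i=(\tfrac34,\tfrac14)\ \text{ if cell $i$ contains a selected burst},\qquad\alpha_i=(0,1)\ \text{ otherwise}.
\]
Let $\nu'$ be the number of bursts that end by time $\sigma$. Up to time $\sigma$ we have $b\le2dz$. So on $\{\nu'\ge n\}$ the process $Y$ stays below $m:=\lfloor2z\rfloor+1$ through the cell of the $n$-th burst. Since $2\kappa\le1$, \eqref{escape} gives
\[
\PP(\nu'\ge n)\le\exp\Big(\kappa(4z+2)-\kappa\Big(\frac n2-P\Big)+\kappa\Big(\frac n4+P\Big)\Big)=e^{-\kappa(n-n_0)/4},
\]
where $n_0:=16z+8+8P$. Hence $\E[\nu']\le n_0+4/\kappa\le C(z+S+N)$. By Lemma \ref{lem-burst}, the sum in (iii) is at most $801g(P+\nu')$. This proves (iii).
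\end{proof}

\section{The algorithm and its regret}
\label{sect-proof}

The algorithm runs in epochs, each of which starts afresh. We first describe an epoch of \emph{order} $k\in\N$, with the notation \eqref{scales} and with its rounds numbered from $1$.

\subsection{The base learner}

Each round is \emph{taken} by a base learner with probability $\frac12$, independently of the past. The base learner uses the strategy of Audibert \& Bubeck \cite{AB}, in the mirror descent form of Audibert, Bubeck, \& Lugosi \cite{ABL}. It keeps a probability vector $q_t(a)=\tau/v_t(a)^2$, with $v_1(a):=h$. In a taken round the learner draws $A_t$ from $q_t$. The update is
\[
\hat\ell_t(a):=\frac{2(1-r_t(a))}{q_t(a)}\one_{\{t\text{ is taken},\ A_t=a\}},\qquad
v_{t+1}(a):=v_t(a)+\hat\ell_t(a)-\lambda_t,
\]
where $\lambda_t\ge0$ is the unique number for which $v_{t+1}$ is positive and $q_{t+1}$ is a probability vector. From now on the gaps are
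\begin{equation}
\label{gap}
\Delta_t(a):=r_t(a)-q_t\cdot r_t.
\end{equation}
The next estimate is standard. We include the proof because we need it at stopping times.

\begin{lem}
\label{lem-base}
For any arm $a$ and any stopping time $\sigma\le\tau$, we have $\E[\sum_{t\le\sigma}\Delta_t(a)]\le4h$.
\end{lem}

\begin{proof}
Let $\Psi(v):=\sum_i\tau/v(i)$, so that $\Psi(v_1)=h$. By the convexity of $\Psi$ and the inequality $\frac1{v+x}\le\frac1v-\frac x{v^2}+\frac{x^2}{v^3}$ for $x\ge0$,
\[
\Psi(v_{t+1})-\lambda_t\le\Psi(v_t+\hat\ell_t)\le\Psi(v_t)-q_t\cdot\hat\ell_t+\sum_i\frac{q_t(i)\hat\ell_t(i)^2}{v_t(i)}.
\]
The last sum has conditional mean at most $2\sum_i\sqrt{q_t(i)/\tau}\le2\sqrt{K/\tau}$. Thus
\[
\E\Big[\sum_{t\le\sigma}q_t\cdot\hat\ell_t\Big]\le\E\Big[\sum_{t\le\sigma}\lambda_t\Big]+3h.
\]
Since $v_{\sigma+1}(a)>0$, we also have $\sum_{t\le\sigma}\lambda_t\le h+\sum_{t\le\sigma}\hat\ell_t(a)$. It remains to note that $\hat\ell_t(i)$ has conditional mean $1-r_t(i)$.
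\end{proof}

\subsection{One epoch}

A round that is not taken is \emph{offered} to the monitors $j\in\cJ$ in decreasing order of $j$, until one of them keeps it. A monitor performs its three operations in each round offered to it, and is frozen in all other rounds. It \emph{keeps} an offered round if it is awake or if it calls its scout. In particular, at most one duel is requested in any round.

To carry out a duel of arm $a$, the learner draws a uniform sign $\varepsilon$. It plays $a$ if $\varepsilon=1$, and a fresh sample from $q_t$ if $\varepsilon=-1$. It then draws a Bernoulli variable $\beta$ with mean $r_t(A_t)$, and reports $\xi_t:=\varepsilon(2\beta-1)$. The conditional mean of $\xi_t$ is $\Delta_t(a)$, and that of the reward is $q_t\cdot r_t+\frac12\Delta_t(a)$. In a round without a duel, the learner plays a sample from $q_t$. Hence, for any stopping time $\sigma\le\tau$,
\begin{equation}
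\label{regret}
\E\Big[\sum_{t\le\sigma}\big(r_t(u_t)-r_t(A_t)\big)\Big]
=\E\Big[\sum_{t\le\sigma}\Delta_t(u_t)\Big]-\frac12\E\Big[\sum_{t\le\sigma}\xi_t\Big].
\end{equation}

Let $Z^j_t$ be the number of tickets that monitor $j$ has issued by round $t$ of the epoch. The epoch ends at
\begin{equation}
\label{sigma}
\sigma:=\tau\wedge\inf\{t:W_t\ge36h\},\qquad\text{where }W_t:=\sum_{j\in\cJ}g_jZ^j_t.
\end{equation}
We call it \emph{profitable} if $W_\sigma\ge36h$. A monitor issues at most two tickets in a round, and $\sum_jg_j\le h/3$. So we always have $W_\sigma\le37h$.

\begin{prop}
\label{prop-epoch}
Let $u\in[K]^\tau$ have $s:=S(u)-1$ switches. Then
\[
\E\Big[\sum_{t\le\sigma}\big(r_t(u_t)-r_t(A_t)\big)\Big]
\le6h-9h\,\PP(\text{the epoch is profitable})+Ch\sqrt s.
\]
\end{prop}

\begin{proof}
{\it Step 1.} We first check that Proposition \ref{prop-monitor} applies to each monitor. For the analysis, let all components run until time $\tau$, and let $(\cF_t)$ be the filtration generated by all random choices. Fix $j$, and let $\mathcal H_j$ be generated by the entire randomization of the base learner, including the choice of taken rounds, and of the monitors $i>j$. None of these components receives information from a monitor $i\le j$. Since the rewards are deterministic, the gaps \eqref{gap} and the rounds $t_1<\dots<t_n$ offered to $j$ are $\mathcal H_j$-measurable. This is where we use that the adversary is oblivious.

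Conditionally on $\mathcal H_j$, monitor $j$ is thus in the setting of Section \ref{sect-explore}, with gaps $\Delta_{t_l}$ and filtration $\cG_{l-1}:=\mathcal H_j\vee\cF_{t_l-1}$ for $l\le n$, and $\cG_n:=\mathcal H_j\vee\cF_\tau$. After its $n$-th round we continue it with zero gaps. The number of offered rounds up to $\sigma$ is a stopping time for this filtration, because $\{\sigma\ge t_l\}\in\cF_{t_l-1}$. Finally, the sequence $(u_{t_l})$ has at most $S:=s+1$ constant pieces.

{\it Step 2.} Since $\sum_j2g_j/\theta_j\le4h$, Proposition \ref{prop-monitor} (i) yields
\begin{equation}
\label{profit}
\frac12\E\Big[\sum_{t\le\sigma}\xi_t\Big]\ge\frac14\E[W_\sigma]-2h\ge9h\,\PP(\text{the epoch is profitable})-2h.
\end{equation}
When $s=0$, the proposition follows from \eqref{regret}, \eqref{profit}, and Lemma \ref{lem-base}. When $s\ge1$, we have $S\le2s$, so it suffices to show that
\begin{equation}
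\label{gapbound}
\E\Big[\sum_{t\le\sigma}\Delta_t(u_t)\Big]\le Ch\sqrt S.
\end{equation}

{\it Step 3.} Choose $j\ge1$ with $16^{j-1}\le S<16^j$. If $j\notin\cJ$, then $h<4^{j+1}K\le16K\sqrt S$. In this case $\tau=h^2/K\le16h\sqrt S$, and \eqref{gapbound} is trivial.

Now let $j\in\cJ$. Let $O^i_t$ be the indicator that round $t$ is offered to monitor $i$, and $D^i_t$ the indicator that its timer is positive at the start of round $t$. With all indices ranging over $\cJ$,
\[
\E[O^i_t\,|\,\cF_{t-1}]=c_i\prod_{l>i}(1-D^l_t),\qquad\text{where }c_i:=\frac12\prod_{l>i}(1-\theta_l)\ge\frac14.
\]
Considering the largest $i>j$ with $D^i_t=1$, if there is one, we see that
\[
\E\Big[\frac{O^j_t}{c_j}+\sum_{i>j}\frac{O^i_tD^i_t}{c_i}\,\Big|\,\cF_{t-1}\Big]=1.
\]
The variable $\Delta_t(u_t)\one_{\{t\le\sigma\}}$ is $\cF_{t-1}$-measurable. Therefore
\[
\E\Big[\sum_{t\le\sigma}\Delta_t(u_t)\Big]
=\frac1{c_j}\E\Big[\sum_{t\le\sigma}O^j_t\Delta_t(u_t)\Big]
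+\sum_{i>j}\frac1{c_i}\E\Big[\sum_{t\le\sigma}O^i_tD^i_t\Delta_t(u_t)\Big].
\]
Apply Proposition \ref{prop-monitor} (iii) to the first term, with $z=37h/g_j$, and Proposition \ref{prop-monitor} (ii) to the other terms. The right side is then at most
\[
C\big(h+g_jS+16^jg_j\big)+C\Big(\E[W_\sigma]+S\sum_{i>j}g_i\Big)\le C\,4^jh\le Ch\sqrt S.
\]
This proves \eqref{gapbound}.
\end{proof}

\subsection{Two-sided doubling}

We can now complete the description of the algorithm. The first epoch has order $0$. \emph{After a profitable epoch the order decreases by $1$, and after any other epoch it increases by $1$.} For $k\le3$ the set $\cJ$ is empty and the epoch cannot be profitable, so the order stays in $\N$.

Let $\tau_i$ and $h_i$ be the parameters of epoch $i$, and let $J_i$ be the interval of $\tau_i$ rounds that starts with its first round. An unprofitable epoch occupies all of $J_i$. A profitable one may end earlier, so the intervals $J_i$ can overlap. The following pathwise estimate controls this overlap.

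\begin{lem}
\label{lem-pack}
Let $\ell=4^kK$ for some $k\in\N$, and let $J$ be an interval of at most $2\ell$ rounds. Then the sum of $\tau_i$, over the epochs that begin in $J$ and satisfy $\tau_i\le\ell$, is at most $17\ell$.
\end{lem}

\begin{proof}
Write the sum as $\Sigma_++\Sigma_-$, where $\Sigma_+$ comes from the profitable epochs and $\Sigma_-$ from the others. The epochs counted in $\Sigma_-$ occupy disjoint intervals $J_i$ within $3\ell$ consecutive rounds. So $\Sigma_-\le3\ell$.

Next, let $\phi_i:=\min(\tau_i,\ell)$. If $\tau_i>\ell$, then $\tau_i\ge4\ell$ and $\phi_{i+1}=\phi_i$. If $\tau_i\le\ell$, then $\phi_{i+1}-\phi_i$ equals $-\frac34\tau_i$ for a profitable epoch, and is at most $3\tau_i$ otherwise. The epochs that begin in $J$ are consecutive, so these increments add up to at least $-\ell$. Hence $\frac34\Sigma_+\le\ell+3\Sigma_-\le10\ell$, and the lemma follows.
\end{proof}

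\begin{proof}[Proof of Theorem \ref{thm-main}]
If $T<K$, then $R_T(u)\le T\le\sqrt{KT}$. So assume $T\ge K$, and write $S:=S(u)$. For $t>T$ set $r_t:=0$ and $u_t:=u_T$, which does not affect $R_T(u)$. Let $L\le T$ be the number of epochs that begin by time $T$, and let $s_i$ be the number of switches of $u$ between consecutive rounds of $J_i$.

{\it Step 1.} By the rule for changing the order,
\[
6(h_{i+1}-h_i)=6h_i-9h_i\one_{\{\text{epoch $i$ is profitable}\}}.
\]
The event $\{i\le L\}$ and the interval $J_i$ are known when epoch $i$ starts. Apply Proposition \ref{prop-epoch} conditionally at that moment, and sum over $i$. The terms above telescope, and we obtain
\begin{equation}
\label{telescope}
R_T(u)\le6\,\E[h_{L+1}]+C\sqrt K\ \E\Big[\sum_{i\le L}\sqrt{s_i\tau_i}\Big].
\end{equation}
The first epoch of any order $k\ge1$ is preceded by an unprofitable epoch of length $4^{k-1}K$. Thus $\tau_i\le4T$ for all $i\le L$, and $h_{L+1}\le4\sqrt{KT}$. Apply Lemma \ref{lem-pack} with $J=[1,T]$ and the largest $\ell=4^kK$ not exceeding $4T$. This gives
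\begin{equation}
\label{total}
\sum_{i\le L}\tau_i\le68T.
\end{equation}

{\it Step 2.} We estimate the last sum in \eqref{telescope} by the usual covering argument for maximal functions. Fix $x>0$, and consider the intervals $J_i$ with $i\le L$ and $s_i>x^2\tau_i$. Go through them in order of nonincreasing length, and select each one that is disjoint from those already selected. The selected intervals contain disjoint sets of switches, so their total length is at most $S/x^2$.

Every interval under consideration meets a selected interval $J_l$ with $\tau_l\ge\tau_i$. It therefore begins in $J_l$ or in the $\tau_l$ rounds before $J_l$. By Lemma \ref{lem-pack},
\[
\sum_{i\le L}\tau_i\one_{\{s_i>x^2\tau_i\}}\le\frac{17S}{x^2}.
\]
Together with \eqref{total}, this implies
\[
\sum_{i\le L}\sqrt{s_i\tau_i}
=\int_0^\infty\sum_{i\le L}\tau_i\one_{\{s_i>x^2\tau_i\}}\,dx
\le\int_0^\infty\min\Big(68T,\frac{17S}{x^2}\Big)dx=68\sqrt{ST}.
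\]
Substituting this into \eqref{telescope} proves \eqref{main}.
\end{proof}

\end{document}
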